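\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{introthm}{Theorem}[section]
\newtheorem{introdef}[introthm]{Definition}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\EE}{\mathbb{E}}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sech}{sech}

\title[NON-EXISTENCE OF SMALL MINIMAL SURFACES IN $\RP^n$]{NON-EXISTENCE OF MINIMAL SURFACES WITH AREA BETWEEN $2\pi$ AND $\pi^2$ IN REAL PROJECTIVE SPACES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
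We prove that a closed minimal surface in $\RP^n$ which is not totally geodesic has area at least $\pi^2$, with equality only for the Clifford torus. This settles the antipodally symmetric case of the least area problem for minimal surfaces in spheres, in every codimension and for every topological type.
\end{abstract}

\maketitle

\section{Introduction}
\noindent Our subject is the area of closed minimal surfaces in the unit sphere $\Sph^n\subset\RR^{n+1}$ and in its quotient
\begin{equation*}
\RP^n=\Sph^n/\{\pm \mathrm{Id}\},
\end{equation*}
both with the metric of constant curvature one.

\begin{introdef}
Let $M$ be a closed connected surface, orientable or not, with a conformal structure. A branched minimal immersion of $M$ in $\Sph^n$ or $\RP^n$ is a smooth non-constant map $X$ which is
\begin{itemize}
\item[(i)] harmonic, and
\item[(ii)] weakly conformal.
\end{itemize}
Its area is counted with multiplicity. We call $X$ totally geodesic if its image lies in a totally geodesic surface.
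\end{introdef}

\noindent Great two-spheres, of area $4\pi$, are the smallest minimal surfaces of $\Sph^n$. S.-Y. Cheng, P. Li and S.-T. Yau \cite{CLY} proved that there is a gap above this value, and it is a long-standing problem to find which surface comes next. In $\Sph^3$ it is the Clifford torus $\Sph^1(1/\sqrt2)\times\Sph^1(1/\sqrt2)$, of area $2\pi^2$. The antipodally symmetric case was treated first, by A. Ros \cite{Ros}, who proved the Willmore conjecture in $\RP^3$. The general case is due to F. Marques and A. Neves \cite{MN}. Both proofs use surfaces parallel to the given one, which is a tool of codimension one.

\medskip\noindent In higher codimension the Veronese projective plane in $\Sph^4$ has area $6\pi<2\pi^2$, and a conjecture of R. Kusner predicts that it comes next (see \cite{NW}). For orientable surfaces, the generalized Willmore conjecture predicts that the Clifford torus keeps its place (see \cite{KW,WX}). Tori are the subject of the recent preprint \cite{Tori}, and J. Bernstein and D. Ketover \cite{BK} study non-orientable surfaces of odd genus by min-max methods.

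\medskip\noindent With no restriction on the topology, the known area bounds descend from the heat kernel comparison of \cite{CLY}; see \cite{DGL,GL,WX}. The work closest to ours is that of P. Wang and Z. Xie \cite{WX}, who combine this comparison with the monotonicity of Riesz means. They obtain the bound $2\pi^2$ for linearly full minimal surfaces of codimension at least seven. To our knowledge the case corresponding to the theorem of Ros has remained open for every $n\geq4$:

\medskip\noindent\textbf{Open Problem.} \textit{Does the Clifford torus have the least area among all closed minimal surfaces in $\RP^n$ that are not totally geodesic?}

\medskip\noindent Here a Clifford torus in $\RP^n$ is the quotient of a Clifford torus of a great three-sphere. It has area $\pi^2$. The answer is affirmative, and branch points may be allowed:

\begin{introthm}\label{main}
Let $X:M\rightarrow\RP^n$ be a branched minimal immersion which is not totally geodesic. Then $\Area(X)\geq\pi^2$. Equality holds if and only if $X$ is an embedding onto a Clifford torus.
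\end{introthm}

\noindent One step, the use of parity on a double cover, follows an idea of C. A. Toro Cardona \cite{Toro}. To exclude free boundary minimal M\"obius bands in the three-ball, he passes to a double cover and observes that the deck transformation changes the sign of the Hopf differential, whereas the explicit form of that differential on an annulus is preserved. We bound the area from below using sum rules for the matrix coefficients of the position vector between eigenfunctions of the Laplacian. On the double cover of a surface in $\RP^n$, the position vector changes sign, as does the Hopf differential, and this forces all coefficients between eigenfunctions of the same parity to vanish. The resulting bound is strong enough to reduce the codimension to one, where \cite{MN} applies.

\medskip\noindent The sum rules we use are those of E. Harrell and J. Stubbe \cite{HS}, in the form for submanifolds given in \cite{EHI}. Weyl's law is combined with such rules in \cite{HS2}. The new ingredient is a system of weights which makes the resulting inequality exact on the great sphere.

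\medskip\noindent Without any symmetry the same inequality improves the bounds of \cite{WX}, and addresses the question in \cite{BK} of optimizing the bounds of \cite{CLY}. In the next statement $A_L=6\pi E(2\sqrt2/3)\approx6.682\pi$ is the area of Lawson's bipolar Klein bottle, where $E$ is the complete elliptic integral of the second kind. This surface is conjectured to minimize the Willmore energy among Klein bottles \cite{HM}.

\begin{introcor}\label{introcor}
Let $x:\Sigma\rightarrow\Sph^n$ be a branched minimal immersion.
\begin{itemize}
\item[(a)] If $\Area(x)\leq6\pi$, then $x(\Sigma)$ lies in a great sphere of dimension at most four.
\item[(b)] If $\Area(x)\leq6.689\pi$, and in particular if $\Area(x)\leq2\pi^2$, then $x(\Sigma)$ lies in a great sphere of dimension at most five.
\item[(c)] If $\Sigma$ is a Klein bottle, then $\Area(x)>6\pi$. Moreover $\Area(x)\geq A_L$, unless $x(\Sigma)$ lies in a great four-sphere and the Laplacian has exactly one eigenvalue in $(0,2)$.
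\end{itemize}
\end{introcor}

\noindent The Veronese surface shows that the dimension in (a) is optimal. Part (b) lowers the codimension required in \cite{WX} from seven to four. We do not settle the non-symmetric conjectures in $\Sph^4$ and $\Sph^5$, and we prove nothing about the Willmore energy of non-minimal surfaces.

\medskip\noindent Section \ref{S2} relates the Hopf differential to the spectrum and collects the classical facts and examples we need. Section \ref{S3} contains the area inequality. In Section \ref{S4} we derive the transformation law on the double cover and prove Theorem \ref{main}. Corollary \ref{introcor} is proved in Section \ref{S5}.

\section{Generalities about minimal surfaces in spheres}\label{S2}
\noindent Unless branch points are mentioned, $x:\Sigma\rightarrow\Sph^n$ is a minimal immersion of a closed connected surface, with induced metric $h$, Gauss curvature $K$ and area $A$. We write
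\begin{equation*}
0=\lambda_0<\lambda_1\leq\lambda_2\leq\ldots
\end{equation*}
for the eigenvalues of $-\Delta$, and $u_0,u_1,\ldots$ for a corresponding real orthonormal basis of $L^2(\Sigma)$. Weyl's law states that $\lambda_j\sim4\pi j/A$. The letter $c$ denotes constants that depend only on the immersion.

\subsection{The Hopf differential} We regard the second fundamental form $II$ of $\Sigma$ in $\Sph^n$ as a tensor with values in $\RR^{n+1}$. Its values are orthogonal to $x$ and to the tangent plane, and
\begin{equation}\label{hess}
\nabla^2x=II-x\,h,\qquad\Delta x=-2x.
\end{equation}
In an isothermal coordinate $z$, the \textit{Hopf differential} is $\Phi=II(\partial_z,\partial_z)dz^2$. Since $II$ is trace-free, $II=\Phi+\overline{\Phi}$. The matrix coefficients of the Hopf differential are governed by the symmetric polynomial
\begin{equation*}
C(\lambda,t)=(t-\lambda)^2-2(t+\lambda).
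\end{equation*}

\begin{prop}\label{hopf}
Let $f$ be a coordinate function of $x$, and let $II_f$ be the corresponding coordinate of $II$, viewed as an endomorphism of $T\Sigma$. If $\Delta u=-\lambda u$, then
\begin{equation}\label{hopfop}
C(\lambda,-\Delta)(fu)=4\dv(II_f\nabla u).
\end{equation}
Consequently, for all $j$ and $k$,
\begin{equation}\label{coeff}
C(\lambda_j,\lambda_k)\int_\Sigma x\,u_ju_k=-4\int_\Sigma(\Phi+\overline\Phi)(\nabla u_j,\nabla u_k).
\end{equation}
\end{prop}

\begin{proof}
Put $J=-\Delta-\lambda$ and $\psi=\langle\nabla f,\nabla u\rangle$. Then $C(\lambda,-\Delta)=J^2-2J-4\lambda$ and
\begin{equation}\label{Jfu}
J(fu)=2fu-2\psi.
\end{equation}
Bochner's formula and \eqref{hess} give
\begin{equation*}
\Delta\psi=(2K-2-\lambda)\psi+2\lambda fu+2\langle II_f,\nabla^2u\rangle.
\end{equation*}
Also $\dv II_f=\dv(\nabla^2f+fh)=(K-1)\nabla f$. Hence
\begin{equation*}
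-J\psi=2\lambda fu+2\dv(II_f\nabla u).
\end{equation*}
Applying $J$ to \eqref{Jfu} now yields \eqref{hopfop}. For \eqref{coeff}, take $u=u_j$, multiply by $u_k$ and integrate by parts.
\end{proof}

\subsection{Sum rules} Consider the non-negative symmetric array
\begin{equation*}
w_{jk}=\left|\int_\Sigma x\,u_ju_k\right|^2.
\end{equation*}
For a polynomial $p$ of degree at most two, set
\begin{equation*}
\EE_\lambda[p]=p(\lambda+2)+2\lambda p''.
\end{equation*}
This is the expectation of $p$ under any distribution with mean $\lambda+2$ and variance $4\lambda$. Note that $\EE_\lambda[C(\lambda,\cdot)]=0$.

\begin{prop}[{\textit{Cf.} \cite{HS,EHI}}]\label{sumrules}
For every $j$ and every polynomial $p$ of degree at most two,
\begin{equation}\label{rule}
\sum_kw_{jk}\,p(\lambda_k)=\EE_{\lambda_j}[p].
\end{equation}
Moreover,
\begin{equation}\label{fourth}
\sum_kw_{jk}\,C(\lambda_j,\lambda_k)^2\leq c(1+\lambda_j)^2.
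\end{equation}
\end{prop}

\begin{proof}
Let $u=u_j$ and $\lambda=\lambda_j$. By Parseval's identity, the left side of \eqref{rule} equals $\sum_f\int_\Sigma fu\;p(-\Delta)(fu)$, where $f$ runs over the coordinates of $x$. It suffices to test three polynomials.

For $p=1$ the sum is $1$, because $\sum f^2=1$. For $p(t)=t-\lambda$ it is $2$, by \eqref{Jfu} and $\sum f\nabla f=0$. For $p=C(\lambda,\cdot)$, equation \eqref{hopfop} turns it into
\begin{equation*}
-4\int_\Sigma\sum_f\langle II_f\nabla u,\,f\nabla u+u\nabla f\rangle.
\end{equation*}
This vanishes, since the values of $II$ are orthogonal to $x$ and to the tangent plane.

Finally, the left side of \eqref{fourth} equals $16\sum_f\|\dv(II_f\nabla u)\|_{L^2}^2$. It is therefore at most $c\|u\|^2_{W^{2,2}}$, and the elliptic estimate gives \eqref{fourth}.
\end{proof}

\subsection{Branch points and codimension one} Surfaces of small area have no branch points:

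\begin{prop}[{\textit{Cf.} \cite[Theorem 6]{LY}}]\label{embedded}
A branched minimal immersion in $\Sph^n$ has area at least $4\pi$. If its area is less than $8\pi$, then it is an embedding.
\end{prop}

\begin{proof}
The cone over the surface is a stationary integral varifold in $\RR^{n+1}$ whose density at infinity is the area divided by $4\pi$. By the monotonicity formula \cite[\S17]{Simon}, this number bounds the density at every point. The density is at least one on the image, and at least two at a multiple point or at the image of a branch point.
\end{proof}

\noindent The next statement is due to F. Almgren \cite{Almgren} in genus zero, where the Hopf differential vanishes, and to F. Marques and A. Neves \cite[Theorem B]{MN} in positive genus.

\begin{thm}\label{codimone}
A closed embedded minimal surface in $\Sph^3$ is a great sphere or has area at least $2\pi^2$. The area equals $2\pi^2$ only for surfaces congruent to the Clifford torus.
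\end{thm}

\subsection{Examples} Two surfaces guide the choices made below.

\begin{ex}[The great sphere]\label{great}
Here $\Phi=0$. By \eqref{coeff}, $w_{jk}$ vanishes unless $C(\lambda_j,\lambda_k)=0$. This equation says that $\lambda_j$ and $\lambda_k$ are consecutive terms of the sequence $\ell(\ell+1)$.
\end{ex}

\begin{ex}[The Veronese surface]\label{veronese}
This surface has area $6\pi$, and its five coordinates span the eigenspace of $\lambda_1=2$. They are the spherical harmonics of degree two on $\RP^2$, and the integral of a product of three of them need not vanish. Since $C(2,2)=-8$, equation \eqref{coeff} shows that the Hopf differential has non-zero coefficients inside the first eigenspace. These are the coefficients that the deck transformation will remove.
\end{ex}

\section{An area inequality}\label{S3}

\subsection{The weights} For $\lambda>0$ let $r=\sqrt{\lambda+1/4}$, and define
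\begin{equation*}
T(\lambda)=\sum_{i=0}^\infty\frac{(-1)^i}{(r+\frac12+i)^2},\qquad b(\lambda)=\frac1{2\lambda}-T(\lambda).
\end{equation*}
With these we form
\begin{gather*}
H_\lambda(t)=\frac{t-\lambda-2}{\lambda}-b(\lambda)\,C(\lambda,t),\\
S(\lambda,t)=C(\lambda,t)\left(b(\lambda)+b(t)-\frac1{\lambda t}\right).
\end{gather*}
Since $(t-\lambda-2)t+(\lambda-t-2)\lambda=C(\lambda,t)$, we have
\begin{equation}\label{HS}
\EE_\lambda[H_\lambda]=0,\qquad H_\lambda(t)+H_t(\lambda)=-S(\lambda,t)\qquad(\lambda,t>0).
\end{equation}
Two constants will appear throughout:
\begin{equation*}
\beta=\frac{\pi^2}{12}-\frac34,\qquad\eta=\frac18-\beta.
\end{equation*}
They satisfy
\begin{equation}\label{num}
0.07246<\beta<0.07247,\qquad0.05253<\eta<0.05254,\qquad\frac1{4\beta}<3.451.
\end{equation}

\begin{prop}\label{weights}
The following properties hold.
\begin{itemize}
\item[(i)] The function $b$ is decreasing, $b(2)=\beta$, and $\frac{1}{2\lambda(\lambda+2)}\leq b(\lambda)\leq\frac1{2\lambda^2}$.
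\item[(ii)] $S(\lambda,t)\geq0$ for all $\lambda,t>2$.
\item[(iii)] $S(2,t)\geq\eta(t-6)^2$ for all $t\geq2$.
\end{itemize}
\end{prop}

\begin{proof}
We start from the classical formula
\begin{equation}\label{fourier}
\int_0^\infty\cos(sy)\sech(\pi s)\,ds=\frac1{2\cosh(y/2)}.
\end{equation}
Multiplying by $y$ and integrating by parts gives
\begin{equation*}
\frac y{2\cosh(y/2)}=\pi\int_0^\infty\sin(sy)\sech(\pi s)\tanh(\pi s)\,ds.
\end{equation*}
On the other hand $T(\lambda)=\int_0^\infty\frac{ye^{-ry}}{2\cosh(y/2)}\,dy$, as one sees by expanding in powers of $e^{-y}$. By Fubini's theorem,
\begin{equation}\label{stieltjes}
T(\lambda)=\int_0^\infty\frac{d\mu}{\lambda+a},\qquad a=s^2+\tfrac14,\quad d\mu=\pi s\sech(\pi s)\tanh(\pi s)\,ds.
\end{equation}
The Taylor expansion of \eqref{fourier} at $y=0$ shows that $\int_0^\infty s^{2i}\sech(\pi s)\,ds$ equals $\frac12,\frac18,\frac5{32}$ for $i=0,1,2$. Integration by parts shows that $\int s^{2i}d\mu$ is $2i+1$ times this number. Therefore
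\begin{equation*}
\int d\mu=\frac12,\qquad\int a\,d\mu=\frac12,\qquad\int a^2d\mu=1.
\end{equation*}

(i) The first of these values gives
\begin{equation*}
b(\lambda)=\frac1\lambda\int\frac{a\,d\mu}{\lambda+a}.
\end{equation*}
The monotonicity and the upper bound follow. The lower bound is Jensen's inequality for the probability measure $2a\,d\mu$, under which $a$ has mean $2$. Since $T(2)=1-\pi^2/12$, we have $b(2)=\beta$.

(ii) Let $\lambda_\pm=(r\pm1)^2-\frac14$, so that $C(\lambda,t)=(t-\lambda_-)(t-\lambda_+)$. Writing $\rho=r+\frac12$, we have $\lambda=\rho(\rho-1)$, $\lambda_+=\rho(\rho+1)$ and $T(\lambda)+T(\lambda_+)=\rho^{-2}$. Thus, for all $\lambda>0$,
\begin{equation*}
b(\lambda)+b(\lambda_+)=\frac1{\rho^2-1}-\frac1{\rho^2}=\frac1{\lambda\lambda_+}.
\end{equation*}
Fix $\lambda>2$. Then $\lambda_->0$ and $(\lambda_-)_+=\lambda$, so the function
\begin{equation*}
y\longmapsto b(\lambda)+b(1/y)-\frac y\lambda,\qquad y>0,
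\end{equation*}
vanishes at both $1/\lambda_+$ and $1/\lambda_-$. It is convex, because $b(1/y)=\frac y2-\int\frac{y}{1+ay}\,d\mu$. Hence it is non-positive between these two points and non-negative elsewhere. The same is true of $C(\lambda,1/y)$, which proves (ii).

(iii) We have $C(2,t)=t(t-6)$ and $b(2)=\frac14-T(2)=T(6)$. By \eqref{stieltjes},
\begin{equation*}
S(2,t)=t(t-6)\big(T(6)-T(t)\big)=(t-6)^2\int\frac{t\,d\mu}{(6+a)(t+a)}.
\end{equation*}
The last integral increases with $t$. At $t=2$ it equals $\frac12(T(2)-T(6))=\eta$.
\end{proof}

\subsection{The inequality} The area enters through Weyl's law, as a contribution from the top of the spectrum.

\begin{thm}\label{ineq}
Let $q_0,q_1,\ldots$ be polynomials of degree at most two, with $q_j=H_{\lambda_j}$ whenever $\lambda_j>2$. Suppose that
\begin{equation}\label{pair}
q_j(\lambda_k)+q_k(\lambda_j)\leq0\qquad\text{whenever }w_{jk}\neq0.
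\end{equation}
Then
\begin{equation*}
A\geq2\pi\sum_{\lambda_j\leq2}\EE_{\lambda_j}[q_j].
\end{equation*}
\end{thm}

\begin{proof}
Abbreviate $d_{jk}=\lambda_k-\lambda_j$, $C_{jk}=C(\lambda_j,\lambda_k)$ and $q_{jk}=q_j(\lambda_k)$. Suppose first that $\lambda_j>2$, so that
\begin{equation*}
q_{jk}=\frac{d_{jk}-2}{\lambda_j}-b(\lambda_j)C_{jk}.
\end{equation*}
Since $d_{jk}^2=C_{jk}+2d_{jk}+4\lambda_j$, Proposition \ref{sumrules} gives
\begin{equation*}
\sum_kw_{jk}d_{jk}=2,\qquad\sum_kw_{jk}d_{jk}^2=4\lambda_j+4,\qquad\sum_kw_{jk}(d_{jk}^4+C_{jk}^2)\leq c\lambda_j^2.
\end{equation*}
In particular $\sum_kw_{jk}d_{jk}(d_{jk}-2)=4\lambda_j$. The Cauchy--Schwarz inequality and the bound $0<b(\lambda_j)\leq\lambda_j^{-2}$ then give
\begin{equation}\label{est}
\begin{gathered}
\sum_kw_{jk}|q_{jk}|\leq c\lambda_j^{-1/2},\qquad\Big|\sum_kw_{jk}d_{jk}q_{jk}-4\Big|\leq c\lambda_j^{-1/2},\\
\sum_kw_{jk}d_{jk}^2|q_{jk}|\leq c\lambda_j^{1/2}.
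\end{gathered}
\end{equation}
For the finitely many $j$ with $\lambda_j\leq2$, the sums $\sum_kw_{jk}(1+d_{jk}^4)$ are finite as well.

For $\varepsilon>0$ put $\chi_j=(1+\varepsilon\lambda_j)^{-1}$, and consider
\begin{equation*}
I_\varepsilon=\sum_{j,k}w_{jk}\chi_j\chi_kq_{jk}.
\end{equation*}
This series converges absolutely, by the first estimate in \eqref{est} and Weyl's law. Symmetrizing in $j$ and $k$, we see from \eqref{pair} that $I_\varepsilon\leq0$.

We now compute its limit as $\varepsilon\rightarrow0$. The rows with $\lambda_j\leq2$ contribute $\sum_{\lambda_j\leq2}\EE_{\lambda_j}[q_j]$, by dominated convergence and \eqref{rule}. For the other rows we use the identity $\chi_k=\chi_j-\varepsilon d_{jk}\chi_j\chi_k$ twice:
\begin{equation*}
\chi_j\chi_k=\chi_j^2-\varepsilon\chi_j^3d_{jk}+\varepsilon^2\chi_j^3\chi_kd_{jk}^2.
\end{equation*}
The first term contributes nothing, since $\sum_kw_{jk}q_{jk}=\EE_{\lambda_j}[H_{\lambda_j}]=0$. By \eqref{est} and $\chi_k\leq1$, the rows with $\lambda_j>2$ therefore add up to
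\begin{equation*}
-4\varepsilon\sum_{\lambda_j>2}\chi_j^3+O\Big(\varepsilon\sum_{\lambda_j>2}\chi_j^3\lambda_j^{-1/2}\Big)+O\Big(\varepsilon^2\sum_{\lambda_j>2}\chi_j^3\lambda_j^{1/2}\Big).
\end{equation*}
By Weyl's law both error terms are $O(\varepsilon^{1/2})$, and
\begin{equation*}
4\varepsilon\sum_{\lambda_j>2}\chi_j^3\longrightarrow\frac A\pi\int_0^\infty\frac{dy}{(1+y)^3}=\frac A{2\pi}.
\end{equation*}
Hence $I_\varepsilon$ tends to $\sum_{\lambda_j\leq2}\EE_{\lambda_j}[q_j]-A/2\pi$, and this number is non-positive.
\end{proof}

\noindent By \eqref{HS} and Proposition \ref{weights}(ii), condition \eqref{pair} is automatic when both eigenvalues exceed $2$. It remains to choose the polynomials at the bottom of the spectrum.

\subsection{The low eigenvalues} We have no information on the eigenvalues in $(0,2)$, so we need a polynomial for every $\lambda\in[0,2]$. We obtain these by interpolating between the endpoints.

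Call a triple $(\gamma,\sigma,g)$ \textit{admissible} if $\gamma$ and $\sigma$ are real numbers, $g$ is a convex polynomial of degree at most two, and
\begin{equation*}
\gamma+\frac{\sigma^2}{4\beta}\leq\frac32,\qquad g(t)\leq(t-6)^2\quad\text{for all }t.
\end{equation*}
The \textit{family} of such a triple consists of the polynomials
\begin{gather*}
p_0(t)=\gamma+\sigma(t-2)-\beta(t-2)^2,\qquad p_2(t)=H_2(t)+\eta g(t),\\
p_\lambda(t)=\Big(1-\frac\lambda2\Big)p_0(t)+\frac\lambda2\,p_2(t)-\beta\lambda(2-\lambda),\qquad0\leq\lambda\leq2.
\end{gather*}
Here $H_2(t)=\frac12(t-4)-\beta t(t-6)$. The four corner values are
\begin{equation}\label{corners}
\begin{aligned}
p_0(0)&=\gamma-2\sigma-4\beta,&\qquad p_0(2)&=\gamma,\\
p_2(0)&=\eta g(0)-2,&p_2(2)&=\eta\big(g(2)-8\big).
\end{aligned}
\end{equation}

\begin{prop}\label{low}
Let $p_\lambda$ and $\tilde p_\lambda$ be the families of two admissible triples, the first being $(\gamma,\sigma,g)$.
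\begin{itemize}
\item[(i)] $p_\lambda(t)+H_t(\lambda)\leq0$ for $0\leq\lambda\leq2<t$.
\item[(ii)] If $p_\lambda(t)+\tilde p_t(\lambda)\leq0$ for $\lambda,t\in\{0,2\}$, then the same holds for all $\lambda,t\in[0,2]$.
\item[(iii)] For $0\leq\lambda\leq2$,
\begin{equation*}
\EE_\lambda[p_\lambda]=\Big(1-\frac\lambda2\Big)\Big(\gamma-\big(\tfrac12+2\beta-\sigma\big)\lambda\Big)+\frac\lambda2\,\eta\,\EE_\lambda[g].
\end{equation*}
\end{itemize}
\end{prop}

\begin{proof}
(i) Fix $t>2$. The left side is a polynomial in $\lambda$ of degree at most two, in which $\lambda^2$ has coefficient $\beta-b(t)\geq0$. It is therefore enough to check the endpoints. At $\lambda=0$ we have $p_0\leq\gamma+\sigma^2/4\beta\leq3/2$, while Proposition \ref{weights}(i) gives
\begin{equation*}
-H_t(0)=1+\frac2t+b(t)\,t(t-2)\geq\frac32+\frac2t-\frac2{t+2}>\frac32.
\end{equation*}
At $\lambda=2$ the left side equals $\eta g(t)-S(2,t)$, which is non-positive by Proposition \ref{weights}(iii).

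(ii) The coefficient of $t^2$ in $p_\lambda(t)$ is at least $-\beta$, because $g$ is convex. The coefficient of $\lambda^2$ is $\beta$. The same holds for $\tilde p$. Hence $p_\lambda(t)+\tilde p_t(\lambda)$ is convex in each variable separately on $[0,2]^2$, and attains its maximum at a corner.

(iii) This follows from
\begin{equation*}
\EE_\lambda[p_0]=\gamma+\sigma\lambda-\beta\lambda(\lambda+4),\qquad\EE_\lambda[H_2]=(\lambda-2)\Big(\frac12-\beta(\lambda+4)\Big).\qedhere
\end{equation*}
\end{proof}

\section{Minimal surfaces in projective spaces}\label{S4}

\subsection{The double cover} Given a branched minimal immersion $X:M\rightarrow\RP^n$, consider
\begin{equation*}
\Sigma=\{(p,y)\in M\times\Sph^n\ |\ X(p)=[y]\}.
\end{equation*}
This is a double cover of $M$, possibly disconnected, with deck transformation $\tau(p,y)=(p,-y)$. The map $x(p,y)=y$ is a branched minimal immersion of each component, and
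\begin{equation}\label{odd}
x\circ\tau=-x,\qquad\Area(x)=2\Area(X).
\end{equation}

\subsection{The transformation law of the Hopf differential} In this subsection $x:\Sigma\rightarrow\Sph^n$ is a minimal immersion of a closed connected surface, and $\tau$ is a smooth involution with $x\circ\tau=-x$. Then $\tau$ is an isometry, so we may choose every $u_j$ to be even or odd under $\tau$.

\begin{prop}[{\textit{Cf.} \cite[Section 4.2]{Toro}}]\label{law}
We have $\tau^*II=-II$. Thus $\tau^*\Phi=-\Phi$ in charts where $\tau$ is holomorphic, and $\tau^*\Phi=-\overline\Phi$ in charts where it is anti-holomorphic. If $u_j$ and $u_k$ have the same parity, then both integrals in \eqref{coeff} vanish. In particular $w_{jk}=0$.
\end{prop}

\begin{proof}
By \eqref{hess}, $II=\nabla^2x+xh$, and this changes sign under the isometry $\tau$. The law for $\Phi$ follows by comparing types. If $u_j$ and $u_k$ have the same parity, then $II(\nabla u_j,\nabla u_k)$ and $xu_ju_k$ are both odd, so their integrals vanish.
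\end{proof}

\noindent Condition \eqref{pair} now concerns only pairs of opposite parity. We may therefore use one family of polynomials for even eigenfunctions and another for odd ones.

\begin{thm}\label{symmetric}
Let $x$ and $\tau$ be as above, and let $m$ be the dimension of the linear span of $x(\Sigma)$. Then
\begin{equation*}
A\geq4\pi+(21-2\pi^2)\,\pi\,(m-3).
\end{equation*}
\end{thm}

\begin{proof}
Let $p^e_\lambda$ and $p^o_\lambda$ be the families of the triples
\begin{equation*}
\Big(2-36\eta,\ \frac35,\ 0\Big)\qquad\text{and}\qquad\Big(1,\ \frac13,\ (t-6)^2\Big),
\end{equation*}
respectively. By \eqref{num}, $0.108<2-36\eta<0.109$, and $\gamma+\sigma^2/4\beta<1.39$ in both cases. So the triples are admissible. From \eqref{corners},
\begin{align*}
p^e_0(0)+p^o_0(0)&=(2-36\eta)+1-\tfrac65-\tfrac23-8\beta<0,\\
p^e_0(2)+p^o_2(0)&=(2-36\eta)+(36\eta-2)=0,\\
p^e_2(0)+p^o_0(2)&=-2+1<0,\\
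p^e_2(2)+p^o_2(2)&=-8\eta+8\eta=0.
\end{align*}
For $\lambda_j\leq2$, let $q_j=p^e_{\lambda_j}$ if $u_j$ is even and $q_j=p^o_{\lambda_j}$ if $u_j$ is odd. For $\lambda_j>2$, let $q_j=H_{\lambda_j}$. Condition \eqref{pair} holds by Proposition \ref{weights}(ii) when both eigenvalues exceed $2$, and by Proposition \ref{low}(i) when exactly one does. In the remaining case it holds by Propositions \ref{law} and \ref{low}(ii).

Next we check that every term in the sum of Theorem \ref{ineq} is non-negative. By Proposition \ref{low}(iii) and \eqref{num}, for $0\leq\lambda\leq2$,
\begin{align*}
\EE_\lambda[p^e_\lambda]&\geq\Big(1-\frac\lambda2\Big)(0.108-0.045\lambda)\geq0,\\
\EE_\lambda[p^o_\lambda]&\geq\Big(1-\frac\lambda2\Big)(1-0.312\lambda)+\frac\lambda2\,\eta\big((\lambda-4)^2+4\lambda\big)\geq0.
\end{align*}
The constant eigenfunction is even and contributes $\EE_0[p^e_0]=2-36\eta$. The coordinates of $x$ span an $m$-dimensional space of odd eigenfunctions with eigenvalue $2$. So at least $m$ further terms are equal to $\EE_2[p^o_2]=12\eta$. Theorem \ref{ineq} gives
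\begin{equation*}
A\geq2\pi(2-36\eta+12\eta m)=4\pi+24\eta\pi(m-3),
\end{equation*}
and $24\eta=21-2\pi^2$.
\end{proof}

\begin{rem}
The great sphere attains equality in Theorem \ref{symmetric}. For $m=5$ the bound exceeds $6.52\pi$, so Example \ref{veronese} shows that the symmetry cannot be dropped.
\end{rem}

\subsection{The Main Theorem} We can now combine the previous results.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $X:M\rightarrow\RP^n$ is not totally geodesic and that $\Area(X)\leq\pi^2$. Let $x:\Sigma\rightarrow\Sph^n$ be its lift. By \eqref{odd},
\begin{equation*}
\Area(x)\leq2\pi^2<8\pi.
\end{equation*}
By Proposition \ref{embedded}, each component of $\Sigma$ has area at least $4\pi$. Hence $\Sigma$ is connected, and the same proposition shows that $x$ is an embedding.

If $x(\Sigma)$ spanned a subspace of dimension $m\geq5$, then Theorem \ref{symmetric} would give
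\begin{equation*}
\Area(x)\geq4\pi+48\eta\pi>6.52\pi>2\pi^2,
\end{equation*}
which is impossible. Thus $x(\Sigma)$ is an embedded minimal surface in a great three-sphere. It is not a great two-sphere, because $X$ is not totally geodesic. By Theorem \ref{codimone}, it is a Clifford torus.

Therefore $X$ is an embedding onto a Clifford torus of $\RP^n$, and $\Area(X)=\pi^2$. This proves both the inequality and the characterization of equality.
\end{proof}

\section{Application to minimal surfaces without symmetry}\label{S5}

\subsection{Application} When there is no deck transformation, the coefficients seen in Example \ref{veronese} may be present. We then have to use a single family of polynomials.

\begin{thm}\label{general}
Let $x:\Sigma\rightarrow\Sph^n$ be a minimal immersion of a closed connected surface. Let $N$ be the number of eigenvalues of $-\Delta$ in $(0,2]$, counted with multiplicity. Then
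\begin{equation*}
A\geq4\pi+\frac{8\pi\eta}{25}(41N-127).
\end{equation*}
In particular, $A>6\pi$ if $N\geq6$, and $A>6.689\pi$ if $N\geq7$.
\end{thm}

\begin{proof}
Let $p_\lambda$ be the family of the triple
\begin{equation*}
\gamma=2-\frac{508}{25}\eta,\qquad\sigma=\frac25,\qquad g(t)=(t-6)^2-\frac8{25}(t-7)^2.
\end{equation*}
By \eqref{num}, $0.9323<\gamma<0.9326$ and $\gamma+\sigma^2/4\beta<1.49$, so the triple is admissible. Since $g(0)=508/25$ and $g(2)=8$, the corner values \eqref{corners} satisfy
\begin{equation*}
p_0(0)<0,\qquad p_0(2)+p_2(0)=0,\qquad p_2(2)=0.
\end{equation*}
Let $q_j=p_{\lambda_j}$ for $\lambda_j\leq2$ and $q_j=H_{\lambda_j}$ otherwise. By Propositions \ref{weights}(ii) and \ref{low}, the latter with $\tilde p=p$, condition \eqref{pair} holds for all pairs.

A direct computation gives
\begin{equation*}
\EE_\lambda[g]=\frac{17\lambda^2-52\lambda+200}{25}=\frac{164}{25}-\frac{(2-\lambda)(17\lambda-18)}{25}.
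\end{equation*}
Set $v=\frac{164}{25}\eta$, so that $v<0.3447$. By Proposition \ref{low}(iii), for $0\leq\lambda\leq2$,
\begin{align*}
\EE_\lambda[p_\lambda]-v&=\Big(1-\frac\lambda2\Big)\Big(\gamma-\big(\tfrac1{10}+2\beta\big)\lambda-v-\eta\,\frac{\lambda(17\lambda-18)}{25}\Big)\\
&\geq\Big(1-\frac\lambda2\Big)(0.9323-0.49-0.3447-0.0673)\geq0.
\end{align*}
The constant eigenfunction contributes $\gamma$. Theorem \ref{ineq} thus yields $A\geq2\pi(\gamma+Nv)$, which is the stated inequality. For the last assertion, \eqref{num} gives $\frac{8\cdot119}{25}\eta>2.0003$ and $\frac{8\cdot160}{25}\eta>2.689$.
\end{proof}

\noindent For Klein bottles we also need the following classification.

\begin{thm}[{\cite{EGJ}; see also \cite{JNP}}]\label{klein}
If a Klein bottle is minimally immersed in a unit sphere with $\lambda_1=2$, then it is isometric to Lawson's bipolar Klein bottle. In particular its area is $A_L<6.683\pi$.
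\end{thm}

\begin{proof}[Proof of Corollary \ref{introcor}]
We may assume that $\Area(x)<8\pi$, so that $x$ is an embedding by Proposition \ref{embedded}. Let $m$ be the dimension of the span of $x(\Sigma)$. The coordinates are eigenfunctions with eigenvalue $2$, so $m\leq N$. Parts (a) and (b) now follow from Theorem \ref{general}.

For (c), suppose that $\Sigma$ is a Klein bottle with $\Area(x)<A_L$. Then $N\leq6$ by Theorem \ref{general}, and $\lambda_1<2$ by Theorem \ref{klein}. Also $m\geq5$, because a Klein bottle does not embed in $\Sph^3$. Hence $m=5$, $N=6$, and there is exactly one eigenvalue in $(0,2)$. Since $N=6$, Theorem \ref{general} gives $\Area(x)>6\pi$.
\end{proof}

\end{document}
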